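\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\qi}{\mathbf i}
\newcommand{\qj}{\mathbf j}
\newcommand{\SU}{\mathrm{SU}_2}
\newcommand{\SL}{\mathrm{SL}_2\C}
\newcommand{\Er}{E_{\mathrm{red}}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\im}{Im}

\theoremstyle{plain}
\swapnumbers
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{remark}
\newtheorem{rmk}[theorem]{Remark}

\begin{document}

\title[Non-triviality of the $A$-polynomial]{Non-triviality of the
$A$-polynomial for knots and links in arbitrary 3-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Dunfield--Garoufalidis and Boyer--Zhang proved that non-trivial knots in
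$S^3$ have non-trivial $A$-polynomials. We prove the same for every knot
in every closed orientable 3-manifold, subject only to the necessary
condition that its exterior have incompressible boundary. More generally,
an irreducible orientable 3-manifold bounded by $k\geq1$ tori, other than
$S^1\times D^2$ or $T^2\times I$, has a family of irreducible characters
whose restriction to the boundary has the maximal dimension $k$. The proof
combines a non-vanishing theorem of Kronheimer and Mrowka with holonomy
perturbations. As a corollary, the eigenvalue variety of a link in $S^3$
detects the unlink.
\end{abstract}

\maketitle

\section{Introduction}

The $A$-polynomial records which $\SL$-representations of a boundary torus
extend over a 3-manifold. To be more specific, let $K$ be a knot in a
closed orientable 3-manifold, and let $N$ be its exterior. Up to sign,
exactly one primitive class $\lambda\in H_1(\partial N)$ has finite order
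in $H_1(N)$. Call this order $n$, and extend $\lambda$ to a basis
$(\mu,\lambda)$. Any representation $\rho\colon\pi_1(N)\to\SL$ can be
conjugated so that
\[
\rho(\mu)=\begin{pmatrix}M&*\\0&M^{-1}\end{pmatrix}
\qquad\text{and}\qquad
\rho(\lambda)=\begin{pmatrix}L&*\\0&L^{-1}\end{pmatrix}.
\]
The pairs $(M,L)$ that occur fill out a plane curve, up to finitely many
points. Its equation is the $A$-polynomial of Cooper, Culler, Gillet, Long
and Shalen \cite{CCGLS}.

The reducible representations always contribute the factor $L^n-1$. As in
\cite{DG}, we call the $A$-polynomial \emph{non-trivial} if some component
of the curve comes from a component of the character variety that contains
an irreducible character. Dunfield and Garoufalidis \cite{DG}, and
independently Boyer and Zhang \cite{BZ}, showed that the $A$-polynomial of
a non-trivial knot in $S^3$ is non-trivial and is not a power of $L-1$.

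What happens in other 3-manifolds? If $\partial N$ is compressible, then
$N$ is the connected sum of a solid torus and a closed manifold, and the
$A$-polynomial is $L-1$. We show that this is the only exception.

\begin{theorem}\label{thm:knot}
Let $K$ be a knot in a closed orientable 3-manifold whose exterior has
incompressible boundary. Then $K$ has non-trivial $A$-polynomial.
Moreover, the $A$-polynomial is not a power of $L-1$, and if $4\nmid n$
it has a non-constant factor prime to $L^n-1$.
\end{theorem}

In particular, a null-homologous knot in any closed orientable 3-manifold
has $A$-polynomial $L-1$ exactly when it bounds a disc.
Theorem~\ref{thm:knot} is the one-component case of a theorem about links.
We write $X(\,\cdot\,)$ for the $\SL$-character variety.

\begin{theorem}\label{thm:main}
Let $N$ be a compact, connected, orientable, irreducible 3-manifold whose
boundary consists of $k\geq1$ tori, and suppose that $N$ is neither
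$S^1\times D^2$ nor $T^2\times I$. Then $X(N)$ has an irreducible component
$X$ which contains the character of an irreducible $\SU$-representation,
and whose image in $X(\partial N)$ has dimension $k$.

Moreover, if no class in $H_1(\partial N)$ has order $4$ in $H_1(N)$, then
$X$ can be chosen so that its image is not contained in the image of the
reducible characters.
\end{theorem}

The dimension $k$ is the largest possible, and the two excluded manifolds
have abelian fundamental group. The homological condition in the last
sentence holds for all links in $\Z/2$-homology spheres.

The deep input to the proof is the following case of a theorem of
Kronheimer and Mrowka. Here $I(Y,\omega)$ is instanton Floer homology, with
complex coefficients, for the bundle whose $w_2$ is dual to $\omega$.

\begin{theorem}[{\cite[Theorem 7.21]{KM2}}]\label{thm:KM}
Let $Y$ be a closed, connected, oriented, irreducible 3-manifold, and let
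$\omega\subset Y$ be a closed 1-manifold which meets some embedded torus
transversely in one point. Then $I(Y,\omega)\neq0$.
\end{theorem}

Several cases of our results were known. For hyperbolic $N$, Thurston's
Dehn surgery theorem provides a component with $k$-dimensional image
\cite{Th,Til}, so the difficulty lies with manifolds containing essential
tori. For knots in $S^3$, the theorem of \cite{DG,BZ} was refined by Boden
\cite{Bo}, who showed that the $M$-degree is positive, and by Baldwin and
Sivek \cite{BS}, who showed that a version of the $A$-polynomial
distinguishes torus knots from all others. For knots in homology spheres,
Collin \cite{Co} gave criteria for non-triviality in terms of the Floer
homology of surgeries. The pillowcase arguments of Zentner \cite{Ze} and of
Lidman, Pinz\'on-Caicedo and Zentner \cite{LPZ} produce curves of
$\SU$-representations for knots in $S^3$ and in homology spheres having no
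irreducible $\SU$-representations. Earlier work on links is described below.

The arguments of \cite{DG,BZ} use the irreducibility of the $0$-surgery and
the simple connectivity of $S^3$. In general we have neither, so we close
up $N$ by attaching copies of $F\times S^1$, where $F$ is a punctured torus.
Floer \cite{Fl} and Kronheimer and Mrowka \cite{KM2} glue the $S^1$ factor
to the meridian of a knot. We instead glue it to slopes chosen by a parity
argument so that no reducible representation survives; for a knot, this
slope is $\lambda$. Shearing holonomy perturbations, as in
\cite{BD,KM1,Ze}, then turn one representation into a $k$-dimensional
family. When the parity argument fails we Dehn fill one torus. This creates
the danger of representations that are central on that torus, which we
remove by a perturbation running through a $T^3$ summand. The effect is
similar to that of the perturbed earring of Hedden, Herald and Kirk
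\cite{HHK}. Finally, when there is a class of order $4$, binary dihedral
representations (compare \cite{Kl}) suffice.

Two questions remain open. We do not know whether the conditions involving
the number $4$ can be dropped from the last assertions of
Theorems~\ref{thm:knot} and~\ref{thm:main}. We also obtain Boden's
refinement only in a weakened form for general knots; see
Remark~\ref{rmk:degree}.

\subsection*{Connection to links in $S^3$}

For links, the role of the $A$-polynomial is played by Tillmann's
eigenvalue variety \cite{Til}. Malabre \cite{Ma} calls a component of this
variety \emph{nontrivially maximal} if it has dimension $k$ and does not
come from the reducible representations. He proved that every non-trivial
Brunnian link other than the Hopf link has such a component. Xie and Zhang
\cite{XZ} proved that every link other than the unknot and the Hopf link
has an irreducible $\SU$-representation. Theorem~\ref{thm:main} decides
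Malabre's property for all links.

\begin{corollary}\label{cor:links}
The eigenvalue variety of a link in $S^3$ has a nontrivially maximal
component if and only if the link is not a split union of unknots and Hopf
links. In particular, in meridian-longitude coordinates, the eigenvalue
variety distinguishes the unlink from every other link.
\end{corollary}

\subsection*{Connection to Dehn filling}

Sivek and Zentner \cite{SZ} showed that, for a non-trivial knot in $S^3$,
the slopes whose fillings have no irreducible $\SU$-representation
accumulate to at most one point. Since our representations are unitary,
this conclusion holds in every 3-manifold.

\begin{corollary}\label{cor:filling}
Let $N$ be the exterior of a knot as in Theorem~\ref{thm:knot}. There is a
non-zero linear function $f\colon H_1(\partial N;\R)\to\R$ such that, for
every slope $\gamma$ with $|f(\gamma)|\geq1$, the fundamental group of the
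filling $N(\gamma)$ has an irreducible $\SU$-representation.
\end{corollary}

\section{Proofs}

We first recall the eigenvalue variety; see \cite{CCGLS,Til} for details.
Let $N$ be a compact, connected, orientable 3-manifold bounded by tori
$T_1,\dots,T_k$, and put
\[
H=H_1(\partial N;\Z)=\bigoplus_r H_1(T_r;\Z).
\]
Let $i^*\colon X(N)\to X(\partial N)=\prod_r X(T_r)$ be restriction. Given
$\rho\colon\pi_1(N)\to\SL$, we can make $\rho(\pi_1(T_r))$ upper triangular.
The top left entry is then a homomorphism $H_1(T_r)\to\C^*$, well defined
up to inversion. A choice of such a homomorphism for each $r$ is a point of
$\Hom(H,\C^*)\cong(\C^*)^{2k}$, which we call an \emph{eigenvalue} of
$\rho$. The inversions generate an action of $(\Z/2)^k$ with quotient
$X(\partial N)$, and the eigenvalues of $\rho$ form the orbit lying over the
restriction of its character.

The \emph{eigenvalue variety} $E(N)$ is the Zariski closure of the set of
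all eigenvalues. When $k=1$, the $A$-polynomial is the reduced equation of
its 1-dimensional part. We need the following standard bound.

\begin{lemma}[{\cite[Proposition 12]{Til}}]\label{lem:dim}
If $N$ is irreducible, then $\dim_\C E(N)\leq k$.
\end{lemma}

Let $\Er(N)$ be the set of eigenvalues of reducible representations. It
consists of the restrictions to $H$ of homomorphisms $H_1(N)\to\C^*$,
together with their images under the inversions. The kernel of
$H\to H_1(N)$ has rank $k$, so $\Er(N)$ is Zariski closed of pure
dimension $k$. For $k=1$ it is the curve $L^n=1$.

We identify $\SU$ with the unit quaternions, and write $\im q$ for the
imaginary part of $q$. Eigenvalues of $\SU$-representations lie in the
compact torus $\T=\Hom(H,\R/2\pi\Z)$, which we embed in $\Hom(H,\C^*)$ by
$\theta\mapsto e^{i\theta}$. All the gauge theory we use is contained in
the next lemma, which assembles known results.

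\begin{lemma}\label{lem:gauge}
Let $(Y,\omega)$ be either a pair as in Theorem~\ref{thm:KM}, or the
connected sum of such a pair with $(T^3,\text{a coordinate circle})$. Let
$R\subset Y$ be a torus meeting $\omega$ transversely in one point. Let
$\kappa_1,\dots,\kappa_e$ be disjoint framed knots missing $\omega\cup R$,
with meridians $m_a$ and longitudes $\ell_a$. Then for all sufficiently
small $(s_1,\dots,s_e)\in\R^e$ there is a homomorphism
\[
\sigma\colon\pi_1\bigl(Y\setminus(\omega\cup\kappa_1\cup\dots\cup\kappa_e)
\bigr)\to\SU
\]
which takes the meridians of $\omega$ to $-1$ and satisfies
\[
\sigma(m_a)=\exp\bigl(s_a\im\sigma(\ell_a)\bigr)\qquad(a=1,\dots,e).
\]
\end{lemma}

\begin{proof}
First, $I(Y,\omega)\neq0$. In the irreducible case this is
Theorem~\ref{thm:KM}. Suppose instead that $Y=Y_0\mathbin\#T^3$. By a
theorem of Scaduto \cite[Theorem 1.3]{Sc}, the sum of four consecutive
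gradings of $I(Y,\omega)$ is isomorphic to $\ker(u^2-64)\otimes H_*(S^3)$.
Here $u^2-64$ acts on four consecutive gradings of $I(Y_0,\omega\cap Y_0)$,
and is nilpotent by a theorem of Fr{\o}yshov \cite[Theorem 9]{Fr}. As
$I(Y_0,\omega\cap Y_0)\neq0$, the kernel is non-zero.

Now add to the Chern--Simons functional the holonomy perturbations
supported in disjoint tubular neighborhoods of the $\kappa_a$ and given by
the class functions $q\mapsto s_a\operatorname{Re}q$. A critical point is
flat near $R$, where the bundle is non-trivial, and so is irreducible.
Floer homology can be computed using such perturbations \cite{BD,Do}. If
there were no critical points, the Floer complex would be zero. So there is
a critical point.

This connection is flat outside the neighborhoods of the $\kappa_a$. Away
from $\omega$ it lifts to a flat $\SU$-connection with holonomy $-1$ around
$\omega$; let $\sigma$ be its holonomy. By a local computation of Floer
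(\cite[Lemma 5]{BD}, \cite[Lemma 7]{KM1}), if $\sigma$ is conjugated so
that $\sigma(\ell_a)=e^{\qi\phi}$, then $\sigma(m_a)=e^{\qi s_a\sin\phi}$,
up to an orientation convention which we absorb into the sign of $s_a$.
This is the stated relation.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\Theta\subset\T$ be the set of eigenvalues of irreducible
$\SU$-representations of $\pi_1(N)$. It is semi-algebraic by the
Tarski--Seidenberg theorem. The heart of the matter is the following.

\begin{claim}\label{claim}
The set $\Theta$ has real dimension at least $k$. If no class in $H$ has
order $4$ in $H_1(N)$, then so does $\Theta\setminus\Er(N)$.
\end{claim}

Let us first see why this suffices. For an irreducible component $X$ of
$X(N)$, let $E_X\subset E(N)$ be the preimage of the Zariski closure of
$i^*(X)$. Let $\Theta_X\subset E_X$ be the semi-algebraic set of
eigenvalues of irreducible $\SU$-representations with character in $X$.
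The finitely many $\Theta_X$ cover $\Theta$, so one of them has dimension
at least $k$. Since $\T$ is totally real in $\Hom(H,\C^*)$, it follows that
$\dim_\C E_X\geq k$. By Lemma~\ref{lem:dim}, the image $i^*(X)$ has
dimension exactly $k$. Under the homological hypothesis, we choose $X$ so
that $\Theta_X\setminus\Er(N)$ has dimension at least $k$, which gives the
second assertion of the theorem as well.

\medskip
We prove the claim first when some class in $H$ has order $4$ in $H_1(N)$.
Twice this class is an element $x$ of order $2$. By Poincar\'e--Lefschetz
duality, the image of $H^1(N;\Z)\to H^1(\partial N;\Z)$ is dual to the
kernel of $H\to H_1(N)$. So there is a homomorphism
$\psi\colon\pi_1(N)\to\Z$ whose restriction to $\partial N$ is dual to
$2x$. It takes even values on each $\pi_1(T_r)$. It also takes an odd value
somewhere, since otherwise $\psi/2$ would show that $x=0$ in $H_1(N)$.

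Let $\R_\psi$ denote $\R$ with $g\in\pi_1(N)$ acting by $(-1)^{\psi(g)}$.
This local system is self-dual and is trivial on $\partial N$. By duality
again, the image of
\[
H^1(N;\R_\psi)\to H^1(\partial N;\R_\psi)\cong\Hom(H,\R)
\]
has dimension $k$. A cocycle $c$ satisfies
$c(gg')=c(g)+(-1)^{\psi(g)}c(g')$, so the formula
\[
\rho_c(g)=e^{\qi c(g)}\,\qj^{\psi(g)}
\]
defines a representation into $\SU$. It has eigenvalue
$c|_H+\frac\pi2\psi|_H$, and these points sweep out a $k$-dimensional
subset of $\T$. Apart from the finitely many 2-torsion points, they all lie
in $\Theta$. Indeed, if $g$ is peripheral and $\rho_c(g)\neq\pm1$, then
$\rho_c(g)$ does not commute with $\rho_c(g')$ when $\psi(g')$ is odd. This
proves the claim in this case.

\medskip
From now on, suppose that no class in $H$ has order $4$ in $H_1(N)$. We
choose slopes using the following lemma, whose proof we postpone.

\begin{lemma}\label{lem:slopes}
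There are primitive classes $\gamma_r\in H_1(T_r)$ and an integer
$k'\in\{k-1,k\}$, with $k'\geq1$, having the following properties.
\begin{enumerate}
\item The manifold $N'$ is irreducible and has incompressible boundary,
where $N'=N$ if $k'=k$, and $N'$ is the Dehn filling of $T_k$ along
$\gamma_k$ if $k'=k-1$.
\item The set
\[
Z=\{\theta\in\T:\ \cos\theta(\gamma_r)=0\text{ for }r\leq k',\ \
\sin\theta(\gamma_r)=0\text{ for }r>k'\}
\]
is disjoint from $\Er(N)$.
\end{enumerate}
\end{lemma}

Let $U$ be any open semi-algebraic neighborhood of $Z$ in $\T$ which is
disjoint from $\Er(N)$. We will show that $\dim(\Theta\cap U)\geq k$.

Extend each $\gamma_r$ to a basis $(\gamma_r,\delta_r)$ of $H_1(T_r)$, and
use the coordinates $\alpha_r=\theta(\gamma_r)$ and
$\beta_r=\theta(\delta_r)$ on $\T$. For a parameter
$p=(s_1,t_1,\dots,s_k,t_k)\in\R^{2k}$, put
$\alpha_r'=\alpha_r+s_r\sin\beta_r$. Define two maps
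$G^\pm\colon\T\times\R^{2k}\to\R^k$ by
\[
G^\pm_r(\theta,p)=
\begin{cases}
\cos\bigl(\alpha_r'+t_r\sin(\alpha_r'+\beta_r)\bigr)&\text{if }r\leq k',\\
\sin\bigl(\alpha_r'\pm t_r\cos\beta_r\bigr)&\text{if }r>k'.
\end{cases}
\]
We will prove:
\begin{itemize}
\item[$(*)$] For every sufficiently small $p$, some representation
$\pi_1(N)\to\SU$ has an eigenvalue $\theta$ with $G^+(\theta,p)=0$ or
$G^-(\theta,p)=0$.
\end{itemize}

To see that $(*)$ is enough, note that the zero set of $G^\pm(\,\cdot\,,0)$
is $Z$. At $p=0$ and $\theta\in Z$, the derivatives of $G_r^\pm$ with
respect to $s_r$ and $t_r$ are, up to sign, $\sin\beta_r$ and
$\cos\beta_r$, and these do not both vanish. As $G^\pm_r$ involves no other
parameters, $\partial G^\pm/\partial p$ is surjective there. By compactness
of $\T$, there is an open ball $B$ about $0\in\R^{2k}$ such that, at every
zero $(\theta,p)\in\T\times B$ of $G^\pm$, the point $\theta$ lies in $U$
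and $\partial G^\pm/\partial p$ is surjective. Shrink $B$ so that $(*)$
holds on it. The representations in $(*)$ are irreducible, because $U$
misses $\Er(N)$, and so their eigenvalues $\theta$ lie in $\Theta\cap U$.

Suppose that $\dim(\Theta\cap U)<k$. Then $\Theta\cap U$ is a finite union
of submanifolds $S$ of dimension less than $k$. The zero set of $G^\pm$ in
$S\times B$ is a manifold of dimension $\dim S+k<2k$, so its projection to
$B$ has measure zero. But by $(*)$ these finitely many projections cover
$B$, a contradiction.

\medskip
To prove $(*)$, we embed $N$ in a closed manifold. Let $F$ be a torus with
an open disc removed, and let $a,b\subset F$ be simple closed curves
crossing once. In $Q=F\times S^1$, consider
\[
\omega_Q=b\times\{\mathrm{pt}\},\qquad R_Q=a\times S^1,\qquad
h=\{\mathrm{pt}\}\times S^1\subset\partial Q.
\]
The torus $R_Q$ meets $\omega_Q$ once, so the commutator of its two
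generators is a meridian of $\omega_Q$. Hence if
$\sigma\colon\pi_1(Q\setminus\omega_Q)\to\SU$ sends this meridian to $-1$,
then $\sigma(h)$ is conjugate to $-\sigma(h)$. That is, $\sigma(h)$ is
traceless.

Attach a collar $T_r\times[0,1]$ to each $T_r=T_r\times\{0\}$. For
$r\leq k'$, glue a copy of $Q$ to $T_r\times\{1\}$, matching $h$ with
$\gamma_r$. If $k'<k$, fill $T_k\times\{1\}$ with a solid torus $W$ having
meridian $\gamma_k$. The resulting closed manifold $Y_0$ is the union of
$N'$ and $k'$ copies of $Q$. These pieces are irreducible and have
incompressible boundary, so $Y_0$ is irreducible.

If $k'=k$, let $Y=Y_0$. If $k'<k$, regard $T^3$ as the union of one more
copy of $Q$ and a solid torus $W'=D^2\times S^1$. Let
\[
(Y,\kappa)=(Y_0,\text{core of }W)\mathbin\#(T^3,\text{core of }W'),
\]
where the sum is formed using balls inside $W$ and $W'$. In both cases let
$\omega$ be the union of the copies of $\omega_Q$, and let $R$ be the torus
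$R_Q$ in the first copy of $Q$. We apply Lemma~\ref{lem:gauge} to the
following $2k$ knots:
\begin{itemize}
\item $\delta_r\times\{1/3\}$, with parameter $s_r$, for every $r$;
\item $(\gamma_r+\delta_r)\times\{2/3\}$, with parameter $t_r$, for
$r\leq k'$;
\item $\kappa$, with parameter $t_k$, if $k'<k$.
\end{itemize}
The knots in the collars are framed by the tori containing them, and the
framing of $\kappa$ is given below. We obtain a homomorphism $\sigma$. None
of the knots, and no part of $\omega$, meets $N$, so $\sigma$ restricts to a
representation of $\pi_1(N)$. Let $\theta$ be an eigenvalue of this
restriction.

Consider first a slab $T\times I$ containing just one of the knots, of
slope $\eta$ and with parameter $s$. The exterior of the knot in the slab
is the product of a pair of pants and a circle, and the circle is $\eta$.
If $\eta'$ is a dual slope, its copies at the two ends of the slab differ
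by the meridian $m^{\pm1}$. When $\sigma(\eta)=\pm1$ we have $\sigma(m)=1$.
Otherwise the whole group of this piece maps into the circle centralizing
$\sigma(\eta)$. In both cases the image is abelian, and crossing the slab
changes an eigenvalue $\vartheta$ by
\[
\vartheta(\eta)\mapsto\vartheta(\eta),\qquad
\vartheta(\eta')\mapsto\vartheta(\eta')\pm s\sin\vartheta(\eta).
\]
The sign depends only on orientations, and we absorb it into $s$.

Thus $\sigma$ has eigenvalue $(\alpha_r',\beta_r)$ on $T_r\times\{1/2\}$.
For $r\leq k'$, crossing the second slab shows that the angle of $\gamma_r$
on $T_r\times\{1\}$ is $\alpha_r'+t_r\sin(\alpha_r'+\beta_r)$. There
$\gamma_r=h$, whose image is traceless. So $G_r^\pm(\theta,p)=0$.

It remains to treat $r=k$ when $k'<k$. The exterior of $\kappa$ in
$W\mathbin\#T^3$ is the union of $T_k\times I$ and $Q$ along a meridional
annulus. Take a base point on this annulus. Then the meridian of $\kappa$
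is $\gamma_k$, it commutes with both $\delta_k$ and $h$, and we can frame
$\kappa$ so that its longitude is $\delta_kh$. Therefore
\[
\sigma(\gamma_k)=\exp\bigl(t_k\im\sigma(\delta_kh)\bigr),
\]
where $\sigma(h)$ is traceless and $(\gamma_k,\delta_k)$ has eigenvalue
$(\alpha_k',\beta_k)$. We may assume $|t_k|<\pi$. There are two cases.

If $\sigma(\gamma_k)\neq\pm1$, then $\sigma(\delta_k)$ and $\sigma(h)$ lie
in its centralizer. After conjugating, we have
$\sigma(\gamma_k)=e^{\qi\alpha_k'}$, $\sigma(\delta_k)=e^{\qi\beta_k}$ and
$\sigma(h)=\pm\qi$. Hence $\im\sigma(\delta_kh)=\pm\qi\cos\beta_k$, and so
$\alpha_k'=\pm t_k\cos\beta_k$.

If $\sigma(\gamma_k)=\pm1$, then $t_k\im\sigma(\delta_kh)=0$ and
$\alpha_k'=0$. So either $t_k=0$, or $\sigma(\delta_k)=\pm\sigma(h)^{-1}$
is traceless and $\cos\beta_k=0$. Again $\alpha_k'=\pm t_k\cos\beta_k$.

In either case one of $G_k^\pm(\theta,p)$ vanishes. This proves $(*)$, and
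with it the claim and the theorem.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:slopes}]
Let $\Lambda\subset H$ consist of the classes of finite order in $H_1(N)$.
By duality, $\Lambda$ is a direct summand of rank $k$ on which the
intersection form of $\partial N$ vanishes. Its image $\bar\Lambda$ in
$H/2H$ is therefore equal to its own orthogonal complement.

We first observe that (2) holds whenever $\Lambda$ contains a class
\[
x=\sum_{r=1}^k a_r\gamma_r\qquad\text{with}\quad a_1+\dots+a_{k'}
\text{ odd}.
\]
Indeed, $Z$ is invariant under the inversions. So if (2) fails, there is
$\theta\in Z$ such that $e^{i\theta}$ is the restriction of a homomorphism
$H_1(N)\to\C^*$. But $\theta(x)\equiv\pi/2\pmod\pi$, so $e^{i\theta(x)}$
has order $4$. Thus the finite order of $x$ in $H_1(N)$ is divisible by
$4$, and some multiple of $x$ has order $4$, contrary to our hypothesis.

Write each $x\in H$ as $\sum x_r$ with $x_r\in H_1(T_r)$. Call $x$
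\emph{odd} if the number of $r$ with $x_r\notin2H_1(T_r)$ is odd. Suppose
that $\Lambda$ contains an odd class $x$. Take $k'=k$ and write
$x_r=a_r\gamma_r$ with $\gamma_r$ primitive, choosing $\gamma_r$
arbitrarily if $x_r=0$. Then $\sum a_r$ is odd, which gives (2). Also (1)
holds, since $N$ is irreducible and is not a solid torus.

Now suppose that $\Lambda$ contains no odd class. Then $\bar\Lambda$ meets
$H_1(T_k;\Z/2)$ only in $0$; in particular $k\geq2$. Since
$\bar\Lambda=\bar\Lambda^\perp$, no non-zero element of $H_1(T_k;\Z/2)$ is
orthogonal to $\bar\Lambda$, and so $\bar\Lambda$ projects onto
$H_1(T_k;\Z/2)$. Hence the projection of $\Lambda$ to $H_1(T_k)$ has finite
odd index $d$. Take $k'=k-1$. For \emph{any} primitive $\gamma_k$, there is
$x\in\Lambda$ with $x_k=d\gamma_k$. Write $x_r=a_r\gamma_r$ for $r<k$. As
$d$ is odd and the class $x$ is not, the sum $a_1+\dots+a_{k-1}$ is odd.
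This gives (2).

Finally, we must choose $\gamma_k$ so that (1) holds. Let $P$ be the piece
of the JSJ decomposition of $N$ containing $T_k$. It has at least two
boundary components, and it is not $T^2\times I$ because $N$ is not. By
Thurston's hyperbolization theorem, $P$ is hyperbolic or Seifert fibered.
If it is hyperbolic, choose $\gamma_k$ so that $P(\gamma_k)$ is hyperbolic
\cite{Th}. If it is Seifert fibered, its base orbifold has Euler
characteristic $\chi\leq-1/2$, and we choose $\gamma_k$ at distance
$\Delta\geq2$ from the fiber. Then $P(\gamma_k)$ is Seifert fibered over an
orbifold with boundary and with Euler characteristic $\chi+1/\Delta\leq0$.
In both cases $P(\gamma_k)$ is irreducible and has incompressible boundary.
The other pieces of $N$ are unchanged, so the same is true of $N'$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:knot}]
Write the exterior as $N=N_0\mathbin\#Y'$, where $Y'$ is closed and $N_0$
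is irreducible with the same boundary as $N$. Since $\partial N$ is
incompressible, $N_0$ is not a solid torus. As
$\pi_1(N)=\pi_1(N_0)*\pi_1(Y')$, we have $E(N)=E(N_0)$ and
$X(N_0)\subset X(N)$, and the order $n$ is the same for both manifolds.
Theorem~\ref{thm:main}, applied to $N_0$, now shows that the $A$-polynomial
is non-trivial.

The image of $H$ in $H_1(N_0)$ is $\Z\oplus\Z/n$. So if $4\nmid n$, the
second part of that theorem gives a curve in $E(N)$ not contained in
$L^n=1$, and hence a factor prime to $L^n-1$. When $n=1$, this shows that
the $A$-polynomial is not a power of $L-1$. When $n>1$, the same follows
because it is divisible by $L^n-1$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:links}]
The exterior $N$ is the connected sum of the exteriors $N_j$ of the
non-split pieces of the link. Each $N_j$ is irreducible and has
torsion-free homology. Since $\pi_1(N)$ is the free product of the
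$\pi_1(N_j)$, we have $E(N)=\prod E(N_j)$ and $\Er(N)=\prod\Er(N_j)$. For
the unknot and the Hopf link, the group is abelian and $E(N_j)=\Er(N_j)$.
Any other $N_j$ is neither $S^1\times D^2$ nor $T^2\times I$, so
Theorem~\ref{thm:main} gives a nontrivially maximal component of $E(N_j)$.
Its product with components of the other $\Er(N_{j'})$ is a nontrivially
maximal component of $E(N)$. This proves the first statement.

The eigenvalue variety of the unlink is $\{L_1=\dots=L_k=1\}$. If $E(N)$
equals this set, then the abelian representations show that all linking
numbers vanish, and so $E(N)=\Er(N)$. The link is therefore a split union
of unknots and Hopf links, and no Hopf link occurs.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:filling}]
By Claim~\ref{claim}, applied to the summand $N_0$ above, the
semi-algebraic set $\Theta$ contains an arc. Lift it to an arc in
$\Hom(H,\R)$ with endpoints $\theta_0\neq\theta_1$, and put
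$f=(\theta_1-\theta_0)/2\pi$. If $|f(\gamma)|\geq1$, then
$\theta(\gamma)\in2\pi\Z$ for some $\theta$ on the arc. An irreducible
$\SU$-representation with this eigenvalue kills $\gamma$, and so factors
through $\pi_1(N(\gamma))$.
\end{proof}

\begin{rmk}\label{rmk:degree}
For a knot as in Theorem~\ref{thm:knot} with $4\nmid n$, the set $Z$ of
Lemma~\ref{lem:slopes} is $\{|M|=1,\ L=\pm i\}$. We showed that every
neighborhood of $Z$ contains infinitely many points of $E(N)$, so the
$A$-polynomial has a zero on $Z$. This is also true when $4\mid n$, because
of the factor $L^n-1$. Consequently the $A$-polynomial either has positive
$M$-degree or is divisible by $L^2+1$. For knots in $S^3$ the first
alternative always holds \cite{Bo}. Whether it holds for every knot as in
Theorem~\ref{thm:knot} is a question that our method does not settle.
\end{rmk}

\end{document}
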